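\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert_2}
\DeclareMathOperator{\ed}{ED}
\DeclareMathOperator{\lcs}{LCS}
\DeclareMathOperator{\score}{sc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\avg}{avg}

\title{Approximate edit distance in a stream}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much memory is needed to estimate the edit distance, or the length of a longest common subsequence, between a pattern of length $n$ and every window of a stream, with additive error $\eps n$. We begin with the randomised communication complexity of comparing two strings, one held by Alice and one by Bob. For every constant $0<\eps\le 1/5$ we prove the following:
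\begin{itemize}
\item If Alice and Bob talk to each other then one message of $n^{\Oh(\log\log\log n/\log\log n)}$ bits is enough, and $n^{\Omega(1/\log\log n)}$ bits are necessary with any number of rounds.
\item If each of them sends a sketch to a third player then $\Omega(n^{1/2-2\eps-\delta})$ bits are necessary, for every $\delta>0$. Sketches that approximate the edit distance within a factor $\alpha$ need $\Omega(n^{1/(2\alpha)-\delta})$ bits.
\end{itemize}
We then show that the first upper bound can be attained in a stream.
\begin{itemize}
\item There is a streaming algorithm with additive error $n/\log\log n$ whose space and worst case time per arriving symbol are both $n^{\Oh(\log\log\log n/\log\log n)}$. It reads the pattern and the text once each.
\end{itemize}
Edit distance can therefore be estimated in a stream in subpolynomial space, although its sketches must have polynomial size. The exponent of the space bound is optimal up to a factor $\Oh(\log\log\log n)$.
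\end{abstract}

\section{Introduction}
We study approximate pattern matching under the edit distance when neither the pattern nor the text fits in memory. The edit distance $\ed(x,y)$ is the least number of insertions, deletions and substitutions that turn $x$ into $y$, and $\lcs(x,y)$ is the length of a longest common subsequence. We give a subpolynomial space streaming algorithm for estimating both, together with lower bounds.

Clifford and Starikovskaya~\cite{CS16} asked whether the distance from a pattern of length $n$ to every window of a stream can be approximated in sublinear space, with no promise that the distance is small. For the Hamming distance they showed that roughly $\sqrt n$ space is enough. Their algorithm rests on the fact that the Hamming distance has short sketches. For the edit distance it has been unclear whether short sketches exist, and whether a streaming algorithm could do without them. We show that they do not exist and that they are not needed.

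For strings of length $n$, an \emph{$\eps$-estimate} of $\ed$ or $\lcs$ is a number within $\eps n$ of the true value. Our results on $\eps$-estimates hold for both measures. Alphabets have size $n^{\Oh(1)}$, logarithms are binary, and $n$ is sufficiently large. Protocols may use shared randomness and must succeed with probability $2/3$. As in~\cite{CS16}, we first consider two communication problems.

\begin{problem}\label{prob:two}
Alice and Bob each hold a string of length $n$. They exchange messages, after which Bob must output an $\eps$-estimate for the two strings.
\end{problem}

\begin{theorem}\label{th:two}
For $\eps\ge1/\log\log n$, Problem~\ref{prob:two} has a one-way protocol which uses $n^{\Oh(\log\log\log n/\log\log n)}$ bits. For $\eps=1/5$ and an alphabet of constant size, every protocol uses $n^{\Omega(1/\log\log n)}$ bits, whatever its number of rounds.
\end{theorem}

In our protocol Alice sends only the symbols at some random positions, but Bob uses the whole of his string. In a sketching scheme both strings are compressed, and each is compressed without knowledge of the other.

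\begin{problem}\label{prob:sketch}
Alice and Bob each hold a string of length $n$. Each sends one message, called a sketch, to Charlie. Charlie sees neither string and must output an $\eps$-estimate.
\end{problem}

For the Hamming distance this change of model costs almost nothing. For the edit distance it raises the complexity to a polynomial, with exponent approaching at least $1/2$ as the error decreases.

\begin{theorem}\label{th:sketch}
Fix constants $0<\eps<1/4$, $\alpha>1$ and $\delta>0$. There is an alphabet of constant size over which Problem~\ref{prob:sketch} requires sketches of $\Omega(n^{1/2-2\eps-\delta})$ bits. If Charlie must instead output a number between $\ed$ and $\alpha\cdot\ed$, then sketches of $\Omega(n^{1/(2\alpha)-\delta})$ bits are required.
\end{theorem}

We now turn to the streaming problem itself.

\begin{problem}\label{prob:stream}
A pattern $P$ of known length $n$ arrives one symbol at a time, and is followed by a text $T$. After each symbol $T[i]$ with $i\ge n$ we must output an $\eps$-estimate for $P$ and $T[i-n+1,i]$. All memory is counted, including what is kept about $P$. The input is independent of the algorithm's random choices.
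\end{problem}

By Theorem~\ref{th:sketch}, an algorithm that compares a sketch of the pattern with a sketch of the window needs polynomial space. Our main result avoids this by letting what it keeps about the text depend on what it kept about the pattern.

\begin{theorem}\label{th:stream}
For $\eps=1/\log\log n$ there is an algorithm for Problem~\ref{prob:stream} whose space and worst case time per arriving symbol are both $n^{\Oh(\log\log\log n/\log\log n)}$. Each output is correct with probability $1-n^{-c}$, for any fixed $c$.
\end{theorem}

If Alice runs a streaming algorithm on her string and sends its memory to Bob, they obtain a protocol for Problem~\ref{prob:two}. Hence Theorem~\ref{th:stream} implies the upper bound of Theorem~\ref{th:two}. In the other direction, Problem~\ref{prob:stream} needs $n^{\Omega(1/\log\log n)}$ space even for $\eps=1/5$ and with unlimited preprocessing of the pattern.

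The guarantee of Theorem~\ref{th:stream} is additive. It is a $(1+o(1))$-approximation when the true value is $\omega(n/\log\log n)$, and we claim no multiplicative guarantee for smaller values. The bounds are asymptotic and the constants are far from practical.

\subsection{Related work and lower bounds}
The space bound of~\cite{CS16} for the Hamming distance was improved in~\cite{SSU20,CGKKP20}. Recently Uzna\'nski~\cite{Uzn26} reached $n^{2/5+o(1)}$ for constant relative error, and polylogarithmic space for error $\eps n$, with a preprocessed pattern. For the edit distance, streaming pattern matching has been studied with a threshold $k$~\cite{KPS21}, for which $\tilde\Oh(k^2)$ space suffices~\cite{BK23}. There are also sketches of size $k\,n^{o(1)}$ for distances up to $k$~\cite{KS24}. Neither gives a saving when $k=\eps n$. Asymmetric streaming algorithms~\cite{SS13,FHRS20} handle large distances, but have free access to one of the strings. For small constant $\eps$ we know of no published $n^{1-\Omega(1)}$ upper bound, even for Problem~\ref{prob:two}.

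The closest earlier work is by Andoni, Krauthgamer and Onak~\cite{AKO10}, who sample one string along a tree and read the other in full. For linear distances they obtain a $(\log n)^{\Oh(1/\gamma)}$-approximation from $n^{\gamma}$ samples. They prove that $n^{\Omega(1/\log\log n)}$ samples are needed, and ask whether $n^{\Oh(\log\log\log n/\log\log n)}$ samples give a polylogarithmic approximation. For linear distances we obtain a $(1+o(1))$-approximation from that many samples. Theorem~\ref{th:two} extends their lower bound from samples to arbitrary messages.

Two recent offline algorithms are also close to ours. Mao and Rubinstein~\cite{MR26} gave approximation schemes running in time $n^2/2^{\log^{\Omega(1)}n}$. We use their observation that an alignment is almost straight at most scales. OpenAI~\cite{OAIa} gave a $(1+\eps)$-approximation of the edit distance between stored strings in time $n^{1+o(1)}$. The general idea of refining estimates on a tree in rounds, with sampled corrections and online learning, is one we recall from that work, and we claim no priority for it. Our reweighting rule is in the style of Clarkson~\cite{Cla95}. The proofs below use no result from these papers.

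The communication lower bound of~\cite{AK10,AJP10} for approximation factor $\alpha$ is $\Omega(\log n/(\alpha\log\log n))$. The embedding into $\ell_1$ of Ostrovsky and Rabani~\cite{OR07} gives short sketches with approximation factor $\exp(\Oh(\sqrt{\log n\log\log n}))$, and its distortion is now known to be optimal up to the constant in the exponent~\cite{OAIb}. Distortion is closely tied to communication, but this quantity is $n^{o(1/\log\log n)}$ and so is smaller than both of our lower bounds. Our hard strings draw on the recursive shifts of~\cite{AKO10}, the Fourier arguments of~\cite{KN06,AK10}, and the device, which we recall from~\cite{OAIb}, of periodic rows in which one shift advances many components. Gaps between one-way and simultaneous communication were previously known for other problems~\cite{BJKS02}.

\section{Overview}\label{sec:overview}
We first put the two measures in a common form, and then describe the ideas behind the three theorems.

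\begin{definition}
A \emph{matching} of strings $x$ and $y$ is a sequence of pairs of positions, called edges, which is strictly increasing in both coordinates. An edge scores $1$ if its two symbols are equal and $\omega$ otherwise, where $\omega\in\{0,1/2\}$ is fixed. The largest total score of a matching is denoted $\score(x,y)$.
\end{definition}

For $\omega=0$ we have $\score(x,y)=\lcs(x,y)$. For $\omega=1/2$ we have $\ed(x,y)=|x|+|y|-2\score(x,y)$. For strings of length $n$ we also have $\ed\ge n-\lcs$.

\begin{lemma}\label{lm:blocks}
Let $x$ and $y$ be cut into labelled blocks of length $L$, and let $X$ and $Y$ be the two strings of labels.
\begin{enumerate}[(a)]
\item A matching of $x$ and $y$ joins at most $|X|+|Y|$ pairs of blocks.
\item At most $L\cdot\lcs(X,Y)$ of its edges join blocks with equal labels.
\item Repeating every symbol of two strings $L$ times multiplies $\score$, $\lcs$ and $\ed$ by exactly $L$.
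\end{enumerate}
\end{lemma}
\begin{proof}
Along the matching, the sum of the two block indices increases whenever the pair of blocks changes. This gives (a). Number the edges in order and group them by their numbers modulo $L$. Two edges of one group lie in different blocks in both strings, so each group induces a matching of $X$ and $Y$. This gives (b) and the upper bound on $\score$ in (c). The lower bound follows by repeating each edge $L$ times.
\end{proof}

\subsection{Communication complexity}
\subsubsection{Problem~\ref{prob:two}: Alice and Bob talk to each other}
We hide a bit $b$ by applying Shamir's secret sharing~\cite{Sha79} recursively $d$ times, so that fewer than $2^d$ shares say nothing about it. The shares determine how Bob's string is relabelled relative to Alice's. The strings are designed so that the randomness of the sharing can be undone by a few insertions and deletions, while the secret cannot. We then add noise. A statistic that involves few shares does not depend on $b$, and one that involves many is destroyed by the noise. The strings have length $d^{\Oh(d)}$ and the lower bound is $\Omega(2^d)$.

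\subsubsection{Problem~\ref{prob:sketch}: Alice and Bob send sketches}
We concatenate $m=n^{1-o(1)}$ short instances with the same secret, and rotate Bob's list by a random amount. A sketch of $S$ bits can say much about only $\Oh(S)$ instances. Charlie learns about $b$ only if both sketches say much about the same instance. The players could try to agree on an instance by looking at their correlated inputs, and we use hypercontractivity to bound how well they can do so, as in work on extracting common randomness~\cite{BM11}.

\subsection{A small space streaming algorithm}
We cut the pattern recursively into $B\approx(\log n)^{1/10}$ parts, which gives a tree of depth $d$. The score of a node against a text interval is the maximum, over all splits of the interval, of the total score of its children. We would like to evaluate this from a sample of only $(\log B)^{\Oh(1)}$ children. There are two obstacles.

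\textbf{Errors accumulate.} The sampling error at one level is much larger than $1/d$. We therefore build up the score in rounds. In round $t$ a node uses the values of all its children from round $t-1$, and uses the sample only for a cautious estimate of their latest increase. Score that the sample misses is then delayed by a round instead of being lost. We can afford $d/\log B$ rounds, so we must show that delays are rare. They happen mainly when different children gain their score in different rounds. In that case the entropy of the round in which score arrives goes up, and this entropy is always $\Oh(\log d)$.

\textbf{There are too many splits.} Some split will look good on the sample by chance. We therefore apply the sample only to a short list of splits, learnt from earlier rounds. The list is beaten by the right split in only a few rounds. For those rounds we keep one more candidate, a narrow corridor around the even split, which at most levels is nearly as good as the right split.

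\section{Communication complexity}
Both lower bounds use one family of strings. Let $d$ be a growing integer, let $q$ be a prime with $d^2\le q\le2d^2$, and put $w=2^d$. A \emph{leaf} is a sequence $\ell\in(\F_q\setminus\{0\})^d$. A \emph{sharing} of $b\in\F_q$ is a function on leaves of the form
$$c(\ell)=b+\sum_{i=1}^d r(\ell_1,\ldots,\ell_{i-1})\,\ell_i \pmod q,$$
where $r$ takes values in $\{0,\ldots,q-1\}$. In a \emph{random sharing} these values are independent and uniform.

The \emph{skeleton} $W$ is a string whose positions are the tuples $(s_1,\ell_1,\ldots,s_d,\ell_d)$, in lexicographic order, where $\ell$ is a leaf and $0\le s_i<q^2$. The symbol at such a position is $(\ell,\sum_i s_i\ell_i \bmod q)$. We obtain $W^c$ from $W$ by replacing each symbol $(\ell,e)$ with $(\ell,e+c(\ell))$.

\begin{lemma}\label{lm:skeleton}
\begin{enumerate}[(a)]
\item If $c$ is a sharing of $0$ then $\lcs(W,W^c)\ge(1-d/q)|W|$.
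\item If $c$ is a sharing of $1$ then $\lcs(W,W^c)\le\frac{2d}{q-1}|W|$.
\item The restriction of a random sharing of $b$ to a set of fewer than $w$ leaves has a distribution that does not depend on $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Map a position of $W^c$ to the position of $W$ obtained by adding $r(\ell_1,\ldots,\ell_{i-1})$ to $s_i$ for every $i$. This preserves symbols and order. It is defined unless one of the sums reaches $q^2$, which happens for at most a $d/q$ fraction of the positions.

(b) Let $W_i$ and $W_i^c$ be the strings obtained by stopping both definitions at depth $i$. Then $W_0$ and $W_0^c$ are two different single symbols. To pass to depth $i+1$, each symbol $(\ell,e)$ is replaced by a block of $q^2$ rows, which we label with that symbol. Row $s$ consists of the symbols $((\ell,j),e+sj)$ in $W_{i+1}$, and $((\ell,j),e+(s+r(\ell))j)$ in $W_{i+1}^c$, for $j=1,\ldots,q-1$.

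Take one row from each string, from blocks with different labels $(\ell,e)$ and $(\ell',e')$. If $\ell\ne\ell'$ the rows have no symbol in common. Otherwise $e\ne e'$, and they have at most one, since $e-e'=aj$ has at most one solution $j$ for any $a\in\F_q$. Applying Lemma~\ref{lm:blocks}(a) to the rows and Lemma~\ref{lm:blocks}(b) to the blocks gives
$$\frac{\lcs(W_{i+1},W_{i+1}^c)}{|W_{i+1}|}\le\frac{\lcs(W_i,W_i^c)}{|W_i|}+\frac2{q-1}.$$

(c) Keep $q$ fixed and use induction on the depth. At depth $0$ the set is empty. At depth $d$, condition on $r(\emptyset)$. For each $j$, the leaves with $\ell_1=j$ then carry an independent random sharing of $b+r(\emptyset)j$ of depth $d-1$. At most one of these groups contains $2^{d-1}$ or more leaves of the set, and its secret $b+r(\emptyset)j$ is uniform whatever $b$ is. By induction the restrictions to the other groups do not depend on their secrets.
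\end{proof}

A \emph{table} $A$ has one bit $A(\ell,e,i)$ for each leaf $\ell$, each $e\in\F_q$ and each $i\in[1,w]$. We write $A^c(\ell,e,i)=A(\ell,e+c(\ell),i)$. A \emph{$\rho$-copy} of a bit vector keeps each bit independently with probability $\rho$, and otherwise replaces it with a uniform bit. Fix a constant $0<\rho<1$. For $b\in\{0,1\}$ let $\mathcal D_b$ be the distribution of $(A,A')$, where $A$ is a uniform table, $c$ is a random sharing of $b$, and $A'$ is a $\rho$-copy of $A^c$. For real functions $f,g$ of a table put
$$\Delta(f,g)=\E_{\mathcal D_0}[f(A)g(A')]-\E_{\mathcal D_1}[f(A)g(A')].$$
Norms of functions are taken with respect to the uniform distribution.

\begin{lemma}\label{lm:fourier}
$|\Delta(f,g)|\le2\rho^w\norm f\norm g$.
\end{lemma}
\begin{proof}
We have $\E_{\mathcal D_b}[f(A)g(A')]=\E_A\E_c[f(A)\,(T_\rho g)(A^c)]$, where the noise operator $T_\rho$ multiplies each parity function of $k$ bits by $\rho^k$. Write $g=g_0+g_1$, where $g_0$ is the part of the Fourier expansion with $k<w$. For a parity $\chi$ of fewer than $w$ bits, $\chi(A^c)$ depends on $c$ at fewer than $w$ leaves. So $\Delta(f,g_0)=0$ by Lemma~\ref{lm:skeleton}(c). Finally $\norm{T_\rho g_1}\le\rho^w\norm g$ and $A^c$ is uniform for each fixed $c$, so the Cauchy--Schwarz inequality bounds each of the two terms of $\Delta(f,g_1)$ by $\rho^w\norm f\norm g$.
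\end{proof}

We can now describe the inputs. Fix a constant $0<\sigma\le1$, put $\rho'=\sigma^2\rho$, and let $m\ge1$ satisfy $\log m\le2^{d/2}$. Choose a shift $s$ uniformly from $\{0,\ldots,\lfloor m/d\rfloor\}$. Draw the pairs $(A_j,A'_{j+s})$ independently from $\mathcal D_b$ for $j=1,\ldots,m$, with indices taken modulo $m$. Alice receives a $\sigma$-copy $X$ of $A=(A_1,\ldots,A_m)$ and Bob receives a $\sigma$-copy $Y$ of $A'=(A'_1,\ldots,A'_m)$.

\begin{lemma}\label{lm:gap}
For every constant $0<\eta<1$ there is a map from $m$-tuples of tables to strings of length $n'=mn_0$ over an alphabet of size $\Oh(\eta^{-2})$, where $n_0=d^{\Oh(d)}$ does not depend on $m$, such that with probability $1-o(1)$ the images of $X$ and $Y$ satisfy
\begin{align*}
n'-\lcs\le\ed&\le\left(\tfrac{1-\rho'}2+o(1)\right)n' &&\text{if }b=0,\\
\ed\ge n'-\lcs&\ge\left(\tfrac12-2\eta-o(1)\right)n' &&\text{if }b=1.
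\end{align*}
\end{lemma}
\begin{proof}
We first use the alphabet $[1,w]\times\{0,1\}$. For $j=1,\ldots,m$ Alice writes a copy of $W$ in which each symbol $(\ell,e)$ is replaced by the \emph{cell}
$$(1,X_j(\ell,e,1))\;(2,X_j(\ell,e,2))\cdots(w,X_j(\ell,e,w)).$$
Bob does the same with $Y$. Each string has $k=m|W|$ cells.

Condition on $s$ and on the sharings $c_1,\ldots,c_m$. Give Alice's cell above the label $(j,\ell,e)$. Give Bob's cell for $(\ell,e)$ in copy $j+s$ the label $(j,\ell,e+c_j(\ell))$. The bits of two cells, one from each player, agree independently with probability $(1+\rho')/2$ if the labels are equal and $1/2$ otherwise. By Hoeffding's inequality, the number of agreements within an interval $J\subseteq[1,w]$ is within $w/d$ of its mean except with probability $2\exp(-2w/d^2)$. There are at most $(mq^{d+1}w)^2=\exp(\Oh(2^{d/2}))$ choices of two labels and an interval. So with probability $1-o(1)$ all these bounds hold.

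Let $b=0$. The first $m-s$ copies of Alice occur in the same order in Bob's string. By Lemma~\ref{lm:skeleton}(a), the strings of labels have a common subsequence of length $(1-o(1))k$. Aligning the corresponding cells, and deleting or inserting the others, gives $\ed\le((1-\rho')/2+o(1))kw$.

Let $b=1$ and take any common subsequence. By Lemma~\ref{lm:skeleton}(b), applied for each $j$, the strings of labels have $\lcs$ equal to $o(k)$. So by Lemma~\ref{lm:blocks}(b) only $o(kw)$ edges join cells with equal labels. For a joined pair of cells with different labels, let $J\subseteq[1,w]$ be the smallest interval containing the indices used by its edges. The pair has at most $|J|/2+w/d$ edges. The intervals that belong to one cell of Alice are disjoint, and there are at most $2k$ joined pairs. Hence $\lcs\le(1/2+o(1))kw$.

It remains to reduce the alphabet. Two random words of length $L$ over $\lceil15\eta^{-2}\rceil$ letters have a common subsequence of length $z=\lceil\eta L\rceil$ with probability at most $\binom Lz^2(\eta^2/15)^z\le2^{-z}$. So for $L=\lceil(2d+3)/\eta\rceil$ there are $2w$ such words with pairwise $\lcs$ at most $\eta L$. Replace each of our $2w$ symbols by its own word. Relative to the length, this does not increase $\ed$, and by Lemma~\ref{lm:blocks}(a,b) it increases $\lcs$ by at most $2\eta$. We have $n_0=|W|wL=d^{\Oh(d)}$.
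\end{proof}

We will have either $n'\le\sqrt n$ or $n-o(n)\le n'\le n$. To reach length exactly $n$, repeat every symbol $\lfloor n/n'\rfloor$ times and append $o(n)$ arbitrary symbols. By Lemma~\ref{lm:blocks}(c), Lemma~\ref{lm:gap} then holds with $n$ in place of $n'$.

Suppose a protocol separates the two cases of Lemma~\ref{lm:gap}. It then finds a uniformly random $b$ with probability $2/3-o(1)$, and we can fix its coins so that this still holds. The two distributions of the messages from which the answer is read are then at $\ell_1$ distance at least $1/2$.

\subsection{Problem~\ref{prob:two}}
We prove the lower bound of Theorem~\ref{th:two}. Take $m=1$, $\sigma=1$, $\rho=0.9$ and $\eta=0.01$, and choose $d=\Theta(\log n/\log\log n)$ with $n_0\le\sqrt n$. The two cases of Lemma~\ref{lm:gap} are $(0.43-o(1))n$ apart, so a $1/5$-estimate separates them.

Let the deterministic protocol use $S$ bits, including a last bit that announces the answer. Its transcripts partition the pairs of tables into at most $2^S$ rectangles $U\times U'$. The numbers $\norm{1_U}^2\norm{1_{U'}}^2$ are the uniform measures of these rectangles and sum to one. By Lemma~\ref{lm:fourier} and the Cauchy--Schwarz inequality,
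$$\frac12\le\sum_{U\times U'}|\Delta(1_U,1_{U'})|\le2\rho^w\sum_{U\times U'}\norm{1_U}\norm{1_{U'}}\le2\rho^w\,2^{S/2}.$$
Therefore $S=\Omega(w)=n^{\Omega(1/\log\log n)}$.\qed

\subsection{Problem~\ref{prob:sketch}}
We now prove Theorem~\ref{th:sketch}. Put $\rho_0=4\eps$ for the first statement and $\rho_0=1-1/\alpha$ for the second. In both cases the claimed exponent is $(1-\rho_0)/2-\delta$. Let $\rho=\rho_0+\delta$. We may assume $\rho<1$, as otherwise there is nothing to prove. Choose $\sigma<1$ with $\rho'>\rho_0$. Then $\rho'/2>2\eps$ in the first case and $\alpha(1-\rho')/2<1/2$ in the second. So for small enough $\eta$, Charlie's output separates the two cases of Lemma~\ref{lm:gap}.

Take $d=\lceil2\log\log n\rceil$ and $m=\lfloor n/n_0\rfloor=n^{1-o(1)}$. Then $\log m\le2^{d/2}$ and $w\ge\log^2n$. With the coins fixed, the sketches are functions $M=M(X)$ and $M'=M'(Y)$ of $S$ bits each. Let $A_{-j}$ denote all the tables of $A$ except $A_j$. We say that Alice \emph{exposes} table $j$ if the sketch $\mu$ that she sends satisfies
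$$\Pr[M=\mu\mid A]>8\Pr[M=\mu\mid A_{-j}].$$
Let $p_j$ be the probability of this event. Define exposure and $p'_j$ for Bob in the same way, using $A'$ and $M'$. These probabilities do not depend on $b$ or $s$, because each of $A$ and $A'$ is uniform.

\begin{lemma}\label{lm:expose}
$\sum_jp_j\le S/(1-\sigma)$, and the same holds for $\sum_jp'_j$.
\end{lemma}
\begin{proof}
We measure information in nats. Write $X[i]$ for the $i^{th}$ bit of the whole tuple $X$, and $X[-i]$ for all its other bits. Let $X^p$ reveal each bit of $X$ independently with probability $p$ and erase the others. Give the bits independent uniform ranks in $[0,1]$, apply the chain rule in order of rank, and average over the ranks. Since the bits are independent, this gives
$$S\ge I(X;M)=\sum_i\int_0^1I\big(X[i];\,M,X^p[-i]\big)\,dp.$$
The tuple $A$ is distributed as a $\sigma$-copy of $X$. So for $p\ge\sigma$ we can generate $A[-i]$ from $X^p[-i]$, and $A[i]$ from $X[i]$, using independent randomness. By the data processing inequality the integrand is then at least $I(A[i];M,A[-i])$. Using the chain rule within each table,
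$$\sum_jI(A_j;M\mid A_{-j})\le\sum_iI\big(A[i];\,M,A[-i]\big)\le\frac S{1-\sigma}.$$
Now draw $A$ uniformly, draw $\mu$ from the distribution of $M$ given $A_{-j}$, and let $z=\Pr[M=\mu\mid A]/\Pr[M=\mu\mid A_{-j}]$. Then $I(A_j;M\mid A_{-j})=\E[z\ln z-z+1]$ and $p_j=\E[z\cdot1_{z>8}]$. The function $z\ln z-z+1$ is non-negative and is at least $z$ for $z>8$. Hence $p_j\le I(A_j;M\mid A_{-j})$.
\end{proof}

Fix $s$. Let $\mathcal H_j$ be the experiment in which the first $j$ pairs of tables are drawn from $\mathcal D_1$ and the others from $\mathcal D_0$. Put $\theta=1/(1+\rho)$.

\begin{lemma}\label{lm:hybrid}
The distributions of $(M,M')$ under $\mathcal H_{j-1}$ and $\mathcal H_j$ are at $\ell_1$ distance at most $32\rho^w+2(p_jp'_{j+s})^\theta$.
\end{lemma}
\begin{proof}
Condition on all tables of $A$ and $A'$ other than $A_j$ and $A'_{j+s}$. They have the same distribution in both experiments and are independent of this pair. Let $F_\mu$ be the probability that $M=\mu$, as a function of $A_j$. Let $G_\nu$ be the probability that $M'=\nu$, as a function of $A'_{j+s}$. Then $\sum_\mu F_\mu=\sum_\nu G_\nu=1$ at every point. The sketches are independent given $A$ and $A'$, so the conditional distance is $\sum_{\mu,\nu}|\Delta(F_\mu,G_\nu)|$.

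Write $F_\mu=F^-_\mu+F^+_\mu$, where $F^+_\mu$ equals $F_\mu$ at the points where $F_\mu>8\,\E F_\mu$ and is zero elsewhere. Split $G_\nu$ in the same way. We have $\sum_\mu\norm{F^-_\mu}\le8$, and any signed sum of the $G_\nu$ is bounded by $1$ in absolute value. So Lemma~\ref{lm:fourier} gives
$$\sum_{\mu,\nu}|\Delta(F^-_\mu,G_\nu)|\le\sum_\mu2\rho^w\norm{F^-_\mu}\le16\rho^w.$$
Exchanging the roles of the players gives $\sum_{\mu,\nu}|\Delta(F^+_\mu,G^-_\nu)|\le16\rho^w$. What remains is
$$\sum_{\mu,\nu}|\Delta(F^+_\mu,G^+_\nu)|\le\sum_{b\in\{0,1\}}\E_{\mathcal D_b}\Big[\sum_\mu F^+_\mu\cdot\sum_\nu G^+_\nu\Big].$$
After removing the conditioning, the two terms are the probabilities, under $\mathcal H_{j-1}$ and under $\mathcal H_j$, that Alice exposes $j$ and Bob exposes $j+s$.

To bound them we use the two-function hypercontractivity theorem~\cite[Section~10.1]{OD14}: if $x$ is a uniform bit vector and $y$ is a $\rho$-copy of $x$, then $\E[\varphi(x)\psi(y)]\le\lVert\varphi\rVert_{1+\rho}\lVert\psi\rVert_{1+\rho}$ for all real $\varphi,\psi$. Let $\varphi(A)$ and $\psi(A')$ be the conditional probabilities of the two exposures. Given the sharings, $A'$ is a $\rho$-copy of a fixed permutation of the bits of $A$. As $\varphi$ and $\psi$ take values in $[0,1]$, we obtain $\E[\varphi(A)\psi(A')]\le(p_jp'_{j+s})^\theta$ in both experiments.
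\end{proof}

Sum Lemma~\ref{lm:hybrid} over $j$ and average over $s$. Each residue modulo $m$ is the shift with probability at most $d/m$. By concavity of $x^\theta$ and Lemma~\ref{lm:expose},
$$\frac12\le32m\rho^w+\frac{2d}m\sum_jp_j^\theta\sum_j(p'_j)^\theta\le o(1)+2d\,m^{1-2\theta}\Big(\frac S{1-\sigma}\Big)^{2\theta}.$$
Since $1-1/(2\theta)=(1-\rho)/2$, it follows that $S\ge n^{(1-\rho)/2-o(1)}\ge n^{(1-\rho_0)/2-\delta}$.\qed

\section{Streaming algorithm}
In this section we prove Theorem~\ref{th:stream}. The notation of the previous section is no longer in use. We work on a RAM with $\Oh(\log n)$-bit words which can draw uniform random integers. Let $B$ be the largest power of two with $B^{10}\le\log n$, and put
$$\lambda=\log B,\qquad d=\lceil(\log n)/\lambda\rceil,\qquad N=B^d,\qquad R=\lceil d/\lambda\rceil,$$
$$K=\lambda^{18},\qquad\kappa=\lambda^{-8},\qquad\delta=2B^{-2}.$$
Then $\lambda=\Theta(\log\log n)$ and $B^9\le d\le B^{11}$.

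Let $r=\lfloor N/n\rfloor<B$, so that $N\le2rn$. We repeat each symbol of $P$ and $T$ exactly $r$ times, and pad the pattern to length $N$ with blanks that score zero against every symbol. Call the resulting pattern $x$ and the resulting text $y$. By Lemma~\ref{lm:blocks}(c), all scores are multiplied by $r$.

Consider the complete $B$-ary tree whose leaves are the positions of $x$. A node $v$ of height $h$ represents a substring $x_v$ of length $B^h$ and has children $v_1,\ldots,v_B$. We write $\avg_j$ for an average over $j\in[1,B]$. Let $g_h=B^{\max(0,h-13)}$.

\begin{definition}
A \emph{state} of a node $v$ of height $h$ is a pair $s=(v,(a,b])$, where $0\le a\le b$ are multiples of $g_h$. Its \emph{value} is $\val(s)=\score(x_v,y[a+1,b])/B^h\in[0,1]$. The state is \emph{short} if $b-a\le B^{h+1}$, and \emph{long} otherwise. A \emph{split} of $s$ is a sequence of states $s_j=(v_j,(a_{j-1},a_j])$ with $a=a_0\le a_1\le\dots\le a_B=b$.
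\end{definition}

The interval of a short state contains at most $B^{15}+1$ possible cuts $a_j$, so the state has at most $B^{16B}$ splits.

Each internal node $v$ has a \emph{sample} $S_v$ of $K$ independent uniform indices from $[1,B]$. The root has \emph{budget} $R$. A child $v_j$ has the same budget as $v$ if $j\in S_v$, and one less otherwise. A node is \emph{active} if its budget is non-negative. Before the pattern arrives, the algorithm draws the samples of the active nodes from the top down. It then stores the symbols of $x$ at the active leaves and nothing else about the pattern.

\subsection{Text processing}
Every state $s$ has \emph{estimates} $0=u_{-1}(s)\le u_0(s)\le\dots\le u_R(s)\le1$, one for each round. For a long state they are all zero. For a short state of a leaf, $u_t(s)=\val(s)$ for all $t\ge0$. The remaining case is defined in Section~\ref{sec:rule}. There $u_t(s)$ depends only on child states whose intervals lie inside that of $s$. It uses their estimates up to round $t$ if the child is in $S_v$, and up to round $t-1$ otherwise. We define the estimates for all nodes and rounds, but the algorithm computes them only for active nodes and only up to each node's budget.

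When $y[b]$ arrives, the algorithm visits the active nodes in order of increasing height. If $g_h$ divides $b$, it computes the estimates of the node's short states that end at $b$, of which there are at most $B^{14}+1$. It also does this for $b=0$ at the start. For the leaves it needs the last $B$ symbols of $y$. An estimate at height $h$ is discarded once its right endpoint is more than $B^{h+2}$ positions old, since no later short state of the parent can contain it. So each active node holds $B^{\Oh(1)}$ numbers.

\subsection{Edit distance}\label{sec:rule}
Let $s=(v,(a,b])$ be a short state of height $h\ge1$. A \emph{candidate} for $s$ is either a split or the \emph{corridor}, denoted $*$. A candidate $q$ gives each child $j$ a number $F^q_t(j)$ in each round $t\ge-1$. For a split $q=(s_1,\ldots,s_B)$ it is $F_t^q(j)=u_t(s_j)$. For the corridor, let $c_j=a+j(b-a)/B$ and put
$$F^*_t(j)=\max_{s'}u_t(s')-\delta,$$
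where $s'=(v_j,(a',b'])$ ranges over the states with
$$\max(a,\,c_{j-1}-B^{h-3})\le a'\le b'\le\min(b,\,c_j+B^{h-3}).$$
The maximum is zero if there is no such state. Let $D^q_t(j)=F^q_t(j)-F^q_{t-1}(j)\ge0$. We define a sampled and an ideal evaluation of $q$:
\begin{align*}
\widehat E_t(q)&=\avg_jF^q_{t-1}(j)+\max_{\theta\ge0}\Big(\frac1K\sum_{j\in S_v}\min(D^q_t(j),\theta)-\kappa\theta\Big),\\
E_t(q)&=\avg_jF^q_{t-1}(j)+\max_{\theta\ge0}\Big(\avg_j\min(D^q_t(j),\theta)-2\kappa\theta\Big).
\end{align*}
Each maximum is attained at $\theta=0$ or at one of the numbers $D^q_t(j)$. The ideal evaluation involves all the children, so the algorithm uses it only from round $t+1$ onwards.

Every split of $s$ starts with weight $1$. Round $t=0,\ldots,R$ has three steps.
\begin{enumerate}[1)]
\item Form a \emph{list} consisting of the corridor and $R+1$ splits, drawn independently with probabilities proportional to their weights.
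\item Let $u_t(s)$ be the largest of the following numbers, or $1$ if that is smaller: the previous estimate $u_{t-1}(s)$; the numbers $\avg_jF^p_{t-1}(j)$ for all splits $p$; and the numbers $\widehat E_t(q)$ for all $q$ in the list.
\item Say that a split $p$ is \emph{missed} in round $t$ if $E_t(p)>E_t(q)$ for every split $q$ in the list. At the start of the next round, double the weight of every missed split.
\end{enumerate}

To answer for $T[i-n+1,i]$, take the root state $s$ with the largest interval inside $(r(i-n),ri]$, and estimate $\score(P,T[i-n+1,i])$ by $(N/r)\,u_R(s)$. This is converted to $\ed$ or $\lcs$ as in Section~\ref{sec:overview}.

\subsection{Analysis}
The path from the root to an active node has at most $R$ steps that leave the sample. So the number of active nodes is at most
$$(d+1)\,2^dB^RK^d=2^{\Oh(d\log\lambda)}=n^{\Oh(\log\log\log n/\log\log n)}.$$
Computing the estimates of one state takes $B^{16B+\Oh(1)}\le2^d$ time and working space. Estimates at height $h$ are multiples of $\frac12(B^2K)^{-h}$ and weights are integers of size at most $2^{R+1}$, so all numbers have $\Oh(\log n)$ bits. This proves the bounds on space and on time per arriving symbol.

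For correctness, fix a root state $s^\circ$ whose interval has length at most $2N$. We will show that $u_R(s^\circ)$ is close to $\val(s^\circ)$. Call a short internal state \emph{accurate} if, in every round $t$ and for every $q$ in that round's list,
\begin{equation}\label{eq:accurate}
E_t(q)\le\widehat E_t(q)\le\avg_jF^q_t(j).
\end{equation}

\begin{lemma}\label{lm:accurate}
Condition on the coins used to draw all lists and on the samples of all nodes of height below $h$. Each short state of a node $v$ of height $h\ge1$ is then inaccurate with probability $B^{-\omega(1)}$, and this event depends only on $S_v$.
\end{lemma}
\begin{proof}
The weights are updated using $E_t$, which does not involve $S_v$. So the conditioning fixes the lists and all the numbers $F^q_t(j)$. For given $t$ and $q$ there are at most $B$ non-empty sets of the form $\{j:D^q_t(j)>z\}$. By Hoeffding's inequality, the fraction of the sample in such a set is within $\kappa$ of its density, except with probability $2e^{-2\kappa^2K}=2e^{-2\lambda^2}=B^{-\omega(1)}$. Take a union bound over the $B^{\Oh(1)}$ rounds, list entries and sets. Since $\min(D,\theta)=\int_0^\theta1_{D>z}\,dz$, the sampled and true averages of $\min(D^q_t(j),\theta)$ then differ by at most $\kappa\theta$ for every $\theta$. This implies~\eqref{eq:accurate}.
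\end{proof}

This probability is too large for a union bound over all states, and the maximisation may prefer the inaccurate ones. The next lemma shows that it cannot collect many of them.

\begin{lemma}\label{lm:upper}
With probability $1-o(1)$ we have $u_R(s^\circ)\le\val(s^\circ)+B^{-2}$.
\end{lemma}
\begin{proof}
Let $s$ be an accurate state of height $h$. By~\eqref{eq:accurate} and monotonicity in $t$, some candidate $q$ has $u_R(s)\le\avg_jF^q_R(j)$. If $q$ is a split $(s_j)$, then $\val(s)\ge\avg_j\val(s_j)$. If $q$ is the corridor, let $s_j$ attain the maximum in $F^*_R(j)$; a child with no eligible state is dropped and counts as zero. Trim each interval so that it starts no earlier than the ends of all the previous ones. This removes at most $2B^{h-3}$ positions from each, and so $\val(s)\ge\avg_j\val(s_j)-\delta$. In both cases
$$u_R(s)-\val(s)\le\avg_j\big(u_R(s_j)-\val(s_j)\big).$$
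Apply this repeatedly, starting from $s^\circ$. Stop at leaves and at long states, where $u_R-\val\le0$, and at inaccurate states, where $u_R-\val\le1$. This selects at most one state for each node, and the selected intervals are nested. The excess $u_R(s^\circ)-\val(s^\circ)$ is at most $\sum_h\phi_h$, where $\phi_h$ is the fraction of nodes of height $h$ whose selected state is inaccurate.

There are only $B^{\Oh(1)}$ states of height above $d-24$ inside the interval of $s^\circ$. With probability $1-o(1)$ none of them is inaccurate. Now let $1\le h\le d-24$ and fix a short state $(z,I)$ of height $h+24$. Each of the $B^{24}$ descendants of $z$ at height $h$ has $B^{\Oh(1)}$ states inside $I$. By Lemma~\ref{lm:accurate} it has an inaccurate one with probability at most some $\pi=B^{-\omega(1)}$, and under the conditioning these events are independent. The probability that at least $B^{11}$ of them occur is at most $(B^{24}\pi)^{B^{11}}\le2^{-B^{11}}=n^{-\omega(1)}$.

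There are $n^{\Oh(1)}$ states $(z,I)$ inside the interval of $s^\circ$, so with probability $1-o(1)$ this happens for none of them. A selected state of height $h$ lies inside the short selected state of its ancestor at height $h+24$. Hence $\phi_h\le B^{-13}$, and $\sum_h\phi_h\le dB^{-13}\le B^{-2}$.
\end{proof}

For the opposite inequality we follow one good alignment. Every state $s$ of height $h\ge1$ has a split with
$$\avg_j\val(s_j)\ge\val(s)-B^{-13}.$$
Indeed, cut its interval according to an optimal matching and round each cut down to a multiple of $g_{h-1}$. Each child loses at most $g_{h-1}-1$ text positions. Starting from $s^\circ$ and choosing such splits, we give every node $v$ a \emph{reference state} $s_v$ and every internal node a \emph{reference split}. They do not depend on the algorithm's random choices. The average of $\val(s_v)$ over the leaves is at least $\val(s^\circ)-B^{-2}$.

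Call a node \emph{live} if its reference state and those of all its ancestors are short. Call a live internal node of height $h$ \emph{bent} if its reference split has $|a_j-c_j|>B^{h-3}$ for some $j$. The next lemma is a version of the observation of Mao and Rubinstein~\cite{MR26}.

\begin{lemma}\label{lm:bent}
At most a $2/B$ fraction of the leaves are not live. The expected number of bent nodes on a uniformly random path from the root to a leaf is at most $2B^8$.
\end{lemma}
\begin{proof}
For $v$ of height $h$, let $Z_v$ be the length of the interval of $s_v$ divided by $B^h$. Along the path this is a non-negative martingale which starts at a value of at most $2$. It exceeds $B$ with probability at most $2/B$, which is the first claim. Stop it when it first does so. Its final value is then at most $B^2$, so the expected sum of its squared increments is at most $2B^2$. At a bent node $|\sum_{i\le j}(Z_{v_i}-Z_v)|>B^{-2}$ for some $j$. The Cauchy--Schwarz inequality then gives $\avg_i(Z_{v_i}-Z_v)^2\ge B^{-6}$, and the second claim follows.
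\end{proof}

\begin{lemma}\label{lm:miss}
The reference split of a live internal node is missed in $\Oh(B\lambda)$ rounds in expectation.
\end{lemma}
\begin{proof}
Condition on the estimates of the children, which fixes all the numbers $E_t(p)$. In any round, imagine drawing one more split from the same distribution as the list. By symmetry it strictly beats all $R+1$ listed splits with probability at most $1/(R+2)$. This probability is the expected fraction of the total weight that is doubled. So the expected total weight after all $R+1$ rounds is at most $eB^{16B}$. A split that was missed $k$ times has weight $2^k$, and Jensen's inequality gives $\E[k]\le\log(eB^{16B})$.
\end{proof}

\begin{lemma}\label{lm:lower}
With probability $1-o(1)$ we have $u_R(s^\circ)\ge\val(s^\circ)-\lambda^{-2}$.
\end{lemma}
\begin{proof}
Put $M=\lambda^4$, so that $\kappa M=1/M$. We give each node $v$ a probability distribution $\mu_v$ on $\{0,\ldots,R+1,\infty\}$, which records the round in which its score arrives. It will satisfy
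\begin{equation}\label{eq:invariant}
u_t(s_v)\ge\mu_v([0,t])\qquad\text{for }-1\le t\le R.
\end{equation}

\emph{Construction.} A node that is not live has all its mass at $\infty$. A live leaf has mass $\val(s_v)$ at $0$ and the rest at $\infty$. In both cases~\eqref{eq:invariant} holds. Let $v$ be a live internal node with reference split $p$. Write $\mu_j=\mu_{v_j}$ and $\bar\mu=\avg_j\mu_j$, and for $0\le t\le R$ put
$$\sigma_t=\avg_j\max\big(0,\;\mu_j(t)-M\bar\mu(t)\big).$$
If $v$ is bent or $s_v$ is inaccurate, let $m_t=\bar\mu(t)$. Otherwise let
$$m_t=\min\Big(\bar\mu(t),\;\sigma_t+\frac2M\bar\mu(t)+\delta\cdot1_{p\text{ is missed in round }t}\Big).$$
We obtain $\mu_v$ from $\bar\mu$ by moving mass $m_t$ from $t$ to $t+1$, for all $0\le t\le R$ at once. Thus $\mu_v([0,t])=\bar\mu([0,t])-m_t$.

We check~\eqref{eq:invariant} by induction on the height. If $m_t=\bar\mu(t)$, then it holds because $u_t(s_v)\ge\avg_jF^p_{t-1}(j)\ge\bar\mu([0,t-1])$. Otherwise $v$ is not bent and $s_v$ is accurate. Rewrite the ideal evaluation as
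$$E_t(q)=\max_{\theta\ge0}\Big(\avg_j\min\big(F^q_t(j),\,F^q_{t-1}(j)+\theta\big)-2\kappa\theta\Big),$$
which is monotone in the numbers $F^q$. As $v$ is not bent, $F^*_{t'}(j)\ge F^p_{t'}(j)-\delta$ for all $t'$ and $j$, and hence $E_t(*)\ge E_t(p)-\delta$. If $p$ is not missed, some listed split $q$ even has $E_t(q)\ge E_t(p)$. By~\eqref{eq:accurate}, and since $E_t(p)\le1$,
$$u_t(s_v)\ge E_t(p)-\delta\cdot1_{p\text{ is missed in round }t}.$$
Taking $\theta=M\bar\mu(t)$ and using~\eqref{eq:invariant} for the children gives $E_t(p)\ge\bar\mu([0,t])-\sigma_t-2\bar\mu(t)/M$. This proves~\eqref{eq:invariant} for $v$.

\emph{Entropy.} Let $m(v)=\sum_tm_t$ be the mass delayed at $v$. We have $m(v)\le\sum_t\sigma_t+\nu(v)$, where
$$\nu(v)=\frac2M+\delta\cdot\#\{\text{rounds in which }p\text{ is missed}\}+1_{v\text{ is bent or }s_v\text{ is inaccurate}}.$$
Let $H$ denote entropy in nats. The function $f(z)=z\ln z-z+1$ is convex and non-negative, with $f'(M)=\ln M$. So $f(z)\ge\max(0,z-M)\ln M$, and
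$$H(\bar\mu)-\avg_jH(\mu_j)=\avg_j\sum_{t:\,\bar\mu(t)>0}\bar\mu(t)\,f\Big(\frac{\mu_j(t)}{\bar\mu(t)}\Big)\ge\ln M\sum_t\sigma_t.$$
A point drawn from $\bar\mu$ is determined by its position after the move and by one bit that says whether it moved. This bit has mean $m(v)$. Comparing it with a bit of mean $z/(1+z)$ shows, by Gibbs' inequality, that its entropy is at most $m(v)\ln(1/z)+\ln(1+z)$ for every $z>0$. With $z=e/M$ we get
$$H(\mu_v)\ge H(\bar\mu)-m(v)(\ln M-1)-e/M.$$
Combining the last two displays with $\sum_t\sigma_t\ge m(v)-\nu(v)$ gives
\begin{equation}\label{eq:entropy}
m(v)\le H(\mu_v)-\avg_jH(\mu_{v_j})+\nu(v)\ln M+e/M.
\end{equation}
For an internal node that is not live, put $m(v)=\nu(v)=0$. Then~\eqref{eq:entropy} holds for it too.

\emph{Total delay.} Sum~\eqref{eq:entropy} over the internal nodes, weighting each by the probability $\pi_v$ that a uniformly random path from the root visits it. Write $\mu^\circ$ for the distribution at the root. The entropies telescope to at most $H(\mu^\circ)\le\ln(R+3)$. All finite mass starts at $0$, so
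$$(R+1)\,\mu^\circ(R+1)\le\sum_{t=0}^{R+1}t\,\mu^\circ(t)=\sum_v\pi_v\,m(v)\le\ln(R+3)+\frac{ed}M+\ln M\sum_v\pi_v\,\nu(v).$$
By Lemmas~\ref{lm:accurate}, \ref{lm:bent} and~\ref{lm:miss},
$$\E\sum_v\pi_v\,\nu(v)\le\frac{2d}M+\Oh(d\delta B\lambda)+2B^8+dB^{-\omega(1)}=\Oh(d/M).$$
Therefore $\E[\mu^\circ(R+1)]=\Oh(\lambda\ln M/M)=o(\lambda^{-2})$. By Markov's inequality, $\mu^\circ(R+1)\le\lambda^{-2}/2$ with probability $1-o(1)$. Finally, by Lemma~\ref{lm:bent} the finite mass of $\mu^\circ$ is at least $\val(s^\circ)-B^{-2}-2/B$. The lemma now follows from~\eqref{eq:invariant} with $t=R$.
\end{proof}

We can now finish the proof of Theorem~\ref{th:stream}. By Lemmas~\ref{lm:upper} and~\ref{lm:lower}, the root state $s$ used for a window satisfies $|u_R(s)-\val(s)|\le\lambda^{-2}$ with probability $1-o(1)$. Its interval omits fewer than $2g_d=2NB^{-13}$ positions of the window in $y$. The error in the score is therefore at most $(N/r)(\lambda^{-2}+2B^{-13})\le4n/\lambda^2$. The error in $\ed$ or $\lcs$ is at most twice this, which is less than $n/\log\log n$. Taking the median of $\Oh(\log n)$ independent copies reduces the failure probability to $n^{-c}$ within the same bounds on time and space.\qed

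\end{document}
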